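\documentclass[11pt, letterpaper]{amsart}
\usepackage{fullpage,amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem*{remark}{Remark}

\newcommand{\F}{\mathbb{F}_q}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Standard bases of unipotent Specht modules constructed by the method of little groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dipper and James conjectured that every unipotent Specht module of $GL_n(\F)$ has a \emph{standard basis}, in which each standard tableau accounts for a polynomial number of vectors. This was known for partitions with two parts. We prove the conjecture for all partitions by applying the method of little groups once for each row. The basis is given by a closed formula, is independent of the coefficient field, and is unitriangular with respect to a Fourier basis of the permutation module. We also express the polynomials as products of sums over the set partitions that index supercharacters of the unipotent upper-triangular matrices.
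\end{abstract}
\maketitle

\section{Introduction}

Supercharacter theories were defined by Diaconis--Isaacs in \cite{DI}, following work of Andr\'e \cite{Andre} and Yan \cite{Yan}, as a substitute for the intractable character theory of the unipotent upper-triangular group $UT_n(\F)$. In \cite{Andrews1}, Andrews shows that the supercharacters of this group can be assembled by the \emph{method of little groups}. One splits off an abelian group of rectangular matrices and attaches to each of its characters a problem about smaller triangular groups. A main reason to want such control of $UT_n(\F)$ is that it offers a way into the representations of $GL_n(\F)$. Here we use the same device to construct bases of the unipotent representations.

\bigbreak

For each partition $\lambda$ of $n$, James \cite{James} defines a \emph{unipotent Specht module} $S^\lambda$ for $GL_n(\F)$, over any field that contains a primitive $p$th root of unity, where $p$ is the characteristic of $\F$. Over $\mathbb{C}$ these are the irreducible unipotent modules. A second construction, by tableaux, is given by Andrews in \cite{Andrews2}. The theory of Specht modules of the symmetric group begins with the basis of standard polytabloids, and the search for an analogue of this basis led Dipper--James \cite{DJ} to the following conjecture. We state it in the form recorded by Guo \cite{Guo}.

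\begin{conj}[Dipper--James]
For each standard tableau $t$ of shape $\lambda$ there are a polynomial $r_t \in \mathbb{Z}[x]$ with $r_t(1)=1$ and a set $\mathcal{B}_t \subseteq S^\lambda$ of size $r_t(q)$, defined independently of the coefficient field, such that the disjoint union of the sets $\mathcal{B}_t$ is a basis of $S^\lambda$.
\end{conj}

The $r_t$ are called \emph{rank polynomials}. For partitions with two parts the conjecture is a theorem of Dipper--James and Brandt--Dipper--James--Lyle \cite{DJ,BDJL}. They take a Fourier transform on each Schubert cell of a Grassmannian and describe the leading terms of $S^\lambda$ by rank conditions. Guo \cite{Guo} reproves this by restricting to $UT_n(\F)$, and Guo--Dipper continue to study the coadjoint orbits of related groups in \cite{GD}. As far as we know, the problem has stayed open for partitions with three or more parts, apart from degenerate cases such as the Steinberg module. Bases of another kind can be extracted from the branching rules for the affine groups \cite{Zel,BDK}, but these are not organized by standard tableaux or by leading terms.

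\bigbreak

We prove the conjecture for every partition (Theorems~\ref{thmbasis} and \ref{thmrank}), together with the properties that make such a basis usable. Each basis vector is an explicit sum of $q$-analogues of polytabloids. The permutation module on flags is a direct sum of \emph{batches} indexed by the row-standard tableaux, and the vectors of $\mathcal{B}_t$ have distinct Fourier basis vectors of the batch of $t$ as their leading terms. The basis restricts to a basis of the vectors whose largest subspace lies in any given union of Schubert varieties. Finally, $r_t$ is a product with one factor for each row of $t$, and it has nonnegative coefficients as a polynomial in $x-1$. For two rows we recover the leading terms and the polynomials of \cite{BDJL}.

\bigbreak

The Fourier transform and the rank conditions are taken from \cite{DJ,BDJL}. What is new is the passage from one row to the next. A character of the abelian group acting on a Schubert cell determines a new flag, and the problem left to its little group is the original problem for the remaining rows, measured against this new flag. As a consequence, when $\lambda$ has three or more parts our batches are twisted versions of the spaces of functions on Schubert cells. We do not prove the variant of the conjecture that asks for independent leading terms in the untwisted cells (see Section~\ref{secfurther}).

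\bigbreak

Section~\ref{secspecht} recalls the unipotent Specht modules. In Section~\ref{seccell} we apply the method of little groups to a Schubert cell and find conditions that every leading term satisfies, and in Section~\ref{secpoly} we build vectors that realize these leading terms. The standard basis is constructed in Section~\ref{secbasis}, and the rank polynomials are computed in Section~\ref{secrank}.

\section{Unipotent Specht modules}\label{secspecht}

Let $\zeta$ be a primitive complex $p$th root of unity, and let $R$ be a nonzero commutative algebra over $\mathbb{Z}[1/p,\zeta]$. Define $\theta:\F^+ \to R^\times$ by $\theta(a) = \zeta^{\mathrm{Tr}(a)}$, where $\mathrm{Tr}$ is the trace to $\mathbb{F}_p$. As $\sum_a \theta(a)=0$ and $q$ is a unit, Fourier inversion holds for $R$-valued functions on any finite $\F$-vector space.

\bigbreak

Let $\lambda = (\lambda_1 \geq \cdots \geq \lambda_d>0)$ be a partition of $n$, and write $\bar\lambda = (\lambda_2,\hdots,\lambda_d)$. A \emph{$\lambda$-flag} in an $n$-dimensional $\F$-vector space $V$ is a chain of subspaces
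\[
        F = (V = F_0 \supseteq F_1 \supseteq \cdots \supseteq F_d = 0) \quad\text{with}\quad \dim F_{i-1}/F_i = \lambda_i.
\]
We put $F_i=0$ for $i>d$. Let $M^\lambda(V)$ be the module of $R$-valued functions on the $\lambda$-flags, with $GL(V)$ acting by $(gf)(F) = f(g^{-1}F)$.

\begin{definition}
The submodule $S^\lambda(V)$ consists of the $f \in M^\lambda(V)$ that satisfy the following condition for all $1 \leq i<d$.
\begin{enumerate}
\item[(S$_i$)] If $F$ is a $\lambda$-flag and $F_{i+1} \subseteq G \subsetneq F_i$, then $\sum f(F')=0$, where the sum is over the $\lambda$-flags $F'$ with $F'_i \supseteq G$ and $F'_k=F_k$ for all $k \neq i$.
\end{enumerate}
\end{definition}

The next result is needed only to identify this module with the one in the conjecture and to quote its dimension.

\begin{thm}[James \cite{James}]\label{thmjames}
If $R$ is a field, then $S^\lambda(V)$ is the unipotent Specht module associated to $\lambda$ (the kernel intersection theorem). Its dimension is
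\[
        q^{\sum_i (i-1)\lambda_i}\,\frac{\prod_{k=1}^n (q^k-1)}{\prod_h (q^h-1)},
\]
where $h$ runs over the hook lengths of $\lambda$.
\end{thm}

We will use the following standard consequence of M\"obius inversion.

\begin{lem}\label{lemmiddle}
Let $\varphi$ be an $R$-valued function on the $b$-dimensional subspaces of an $\F$-vector space $A$, with $2b>\dim A$. If $\sum_{W \supseteq G}\varphi(W)=0$ for every subspace $G$ with $\dim G<b$, then $\varphi=0$.
\end{lem}

\begin{proof}
Let $\mu(G) = (-1)^{\dim G}q^{\binom{\dim G}{2}}$, so that $\sum_{G \subseteq D}\mu(G)=0$ for every nonzero subspace $D$. Fix $W_0$ of dimension $b$. Every $b$-dimensional subspace meets $W_0$ nontrivially, hence
\[
        0 = \sum_W \varphi(W)\sum_{G \subseteq W \cap W_0}\mu(G) = \sum_{G \subseteq W_0}\mu(G)\sum_{W \supseteq G}\varphi(W) = \mu(W_0)\varphi(W_0).
\]
As $\mu(W_0)$ is a unit, $\varphi(W_0)=0$.
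\end{proof}

\section{The method of little groups on a Schubert cell}\label{seccell}

Fix an ordered basis $e = (e_1,\hdots,e_n)$ of $V$, and let $E_j = \langle e_1,\hdots,e_j\rangle$. For $I \subseteq [n]$, write $a_j(I) = |I \cap [j]|$, with $a_0(I)=0$. The \emph{type} of a subspace $W \subseteq V$ is the set
\[
        I(W) = \{j \mid e_j \notin E_{j-1}+W\}.
\]
Observe that
\begin{equation}\label{eqtype}
        a_j(I(W)) = \dim (E_j+W)/W.
\end{equation}
We use two orders on the subsets of $[n]$ of size $\lambda_1$.
\begin{enumerate}
\item We write $J \preceq I$ if $a_j(J) \leq a_j(I)$ for all $j$. A collection $\mathcal{I}$ of such subsets is \emph{closed} if $J \preceq I \in \mathcal{I}$ implies $J \in \mathcal{I}$.
\item We write $J<I$ if the largest element of the symmetric difference lies in $J$. This is a total order that refines $\preceq$.
\end{enumerate}
The subspaces of a given type form a Schubert cell, and the closed collections correspond to the unions of Schubert varieties. Let $M_I \subseteq M^\lambda(V)$ consist of the functions supported on the flags with $I(F_1)=I$. We write $f_I$ for the component of $f$ in $M_I$, and $M_\mathcal{I} = \bigoplus_{I \in \mathcal{I}}M_I$.

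\bigbreak

Fix $I$ with $|I|=\lambda_1$, and let
\[
        V_I = \langle e_a \mid a \in I\rangle, \quad \bar V = \langle e_b \mid b \notin I\rangle, \quad\text{and}\quad B_I = \{(a,b) \mid a \in I,\ b \notin I,\ a<b\}.
\]
Let $\mathfrak{n}_I$ be the space of matrices supported on the positions $(a,b) \in B_I$, and let $\mathfrak{x}_I$ be the space of their transposes. Thus $u \in \mathfrak{n}_I$ maps $\bar V$ to $V_I$ and kills $V_I$, while $X \in \mathfrak{x}_I$ maps $V_I$ to $\bar V$ and kills $\bar V$. The group $N_I = 1+\mathfrak{n}_I$ is an abelian subgroup of $UT_n(\F)$, and its characters are
\[
        \psi_X(1+u) = \theta(\tr Xu) \qquad (X \in \mathfrak{x}_I).
\]
We regard a $\bar\lambda$-flag $\bar F$ in $\bar V$ as the $\lambda$-flag $V \supseteq \bar V \supseteq \bar F_1 \supseteq \cdots$. By row reduction, every $\lambda$-flag with $I(F_1)=I$ is $g\bar F$ for a unique $g \in N_I$ and a unique $\bar F$. Define $\Phi_X : M^{\bar\lambda}(\bar V) \to M_I$ by
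\[
        \Phi_X(h)(g\bar F) = \psi_X(g)h(\bar F).
\]
Each $\Phi_X$ is injective, and Fourier inversion gives
\begin{equation}\label{eqfourier}
        M_I = \bigoplus_{X \in \mathfrak{x}_I}\Phi_X\big(M^{\bar\lambda}(\bar V)\big).
\end{equation}

We now attach a flag in $\bar V$ to each $X$. Let $w_j = Xe_j$ if $j \in I$, and let $w_j=e_j$ otherwise. Define
\[
        Z_j = \langle w_1,\hdots,w_j\rangle = XE_j+(E_j \cap \bar V) \quad\text{and}\quad z_j(X) = \dim Z_j.
\]
Deleting from $w_1,\hdots,w_n$ each vector that lies in the span of its predecessors leaves an ordered basis $e^X$ of $\bar V$, whose first $z_j(X)$ vectors span $Z_j$. If $X[j]$ is the submatrix of $X$ with rows $b>j$ and columns $a \leq j$, then
\begin{equation}\label{eqz}
        z_j(X) = j-a_j(I)+\rank X[j].
\end{equation}
Let $S_X$ be the set of $h \in S^{\bar\lambda}(\bar V)$ that are supported on the flags $\bar F$ with
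\begin{equation}\label{eqsupport}
        \dim (Z_j+\bar F_1)/\bar F_1 \leq a_j(I) \quad\text{for all } j.
\end{equation}
By \eqref{eqtype}, this says that the type of $\bar F_1$ \emph{with respect to the basis $e^X$} belongs to the closed collection
\[
        \mathcal{J}(X) = \{J \mid a_{z_j(X)}(J) \leq a_j(I) \text{ for all } j\}.
\]

\begin{example}
Let $\lambda=(2,2,2)$ and $I=\{1,3\}$. Then
\[
        N_I = \left\{\left(\begin{array}{llllll}
        1 & * & 0 & * & * & \circ \\
        0 & 1 & 0 & 0 & 0 & 0 \\
        0 & 0 & 1 & * & * & * \\
        0 & 0 & 0 & 1 & 0 & 0 \\
        0 & 0 & 0 & 0 & 1 & 0 \\
        0 & 0 & 0 & 0 & 0 & 1
        \end{array}\right)\right\}.
\]
If $Xe_1=e_6$ and $Xe_3=0$, then $\psi_X$ reads the entry marked $\circ$, and $e^X = (e_6,e_2,e_4,e_5)$. Condition \eqref{eqsupport} says that the plane $\bar F_1$ meets $\langle e_6,e_2\rangle$ nontrivially.
\end{example}

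\begin{prop}\label{propleading}
Suppose that $f \in S^\lambda(V)$ and that $f_J=0$ for all $J>I$. Then
\[
        f_I \in \bigoplus_{X \in \mathfrak{x}_I}\Phi_X(S_X).
\]
\end{prop}

\begin{proof}
The group $N_I$ preserves $S^\lambda(V)$ and every $M_J$. Replacing $f$ by $|N_I|^{-1}\sum_{g \in N_I}\psi_X(g)\,gf$, we may therefore assume that $f_I = \Phi_X(h)$ for a single $X$. Conditions (S$_2$), \dots, (S$_{d-1}$) for $f$ show that $h \in S^{\bar\lambda}(\bar V)$. Fix $\bar F$ and $j$ for which the inequality in \eqref{eqsupport} fails. We must show that $h(\bar F)=0$.

\bigbreak

Let $Y=\bar F_1$. For a subspace $W \supseteq Y$ of codimension $\lambda_1$ in $V$, let $\varphi(W)$ be the value of $f$ on the flag $V \supseteq W \supseteq \bar F_1 \supseteq \bar F_2 \supseteq \cdots$. Define
\[
        A = E_j+Y \quad\text{and}\quad W_0 = A \cap \bar V = (E_j \cap \bar V)+Y,
\]
and choose a complement $T$ to $W_0$ in $\bar V$. Then $A = (E_j \cap V_I) \oplus W_0$ and $A \oplus T = E_j+\bar V$. Let $\xi:A \to T$ be $X$ followed by the projection of $\bar V$ onto $T$ along $W_0$. Note that $\xi(W_0)=0$. Put $b = \dim W_0/Y$. Since $Z_j+Y = XE_j+W_0$, the failure of \eqref{eqsupport} means that $b+\rank\xi>a_j(I)$, or equivalently that
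\begin{equation}\label{eqmiddle}
        2b > a_j(I)+b-\rank \xi = \dim(\ker\xi/Y).
\end{equation}
For $Y \subseteq W' \subseteq A$ with $\dim W'=\dim W_0$, define
\[
        \varphi'(W') = \sum_{u \in \Hom(T,A)}\theta(-\tr \xi u)\,\varphi\big(W' \oplus (1+u)T\big).
\]
The subspace $W' \oplus (1+u)T$ depends only on $u$ modulo $\Hom(T,W')$. Hence $\varphi'(W')=0$ unless $W' \subseteq \ker\xi$.

\bigbreak

Let $Y \subseteq G' \subseteq A$ with $\dim G'<\dim W_0$, fix $u$, and put $G = G' \oplus (1+u)T$. By (S$_1$), the sum of $\varphi(W)$ over all $W \supseteq G$ is zero. Each such $W$ satisfies $E_j+W \supseteq E_j+\bar V$. If this containment is strict, then the elements of $I(W)$ greater than $j$ form a proper subset of the elements of $I$ greater than $j$. In that case $I(W)>I$, and $\varphi(W)=0$. The remaining $W$ lie in $A \oplus T$, and they are exactly the subspaces $W' \oplus (1+u)T$ with $W' \supseteq G'$. Multiplying by $\theta(-\tr\xi u)$ and summing over $u$, we obtain
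\[
        \sum_{W' \supseteq G'}\varphi'(W')=0.
\]
By \eqref{eqmiddle} and Lemma~\ref{lemmiddle}, applied in $\ker\xi/Y$, it follows that $\varphi'=0$.

\bigbreak

Finally, we evaluate $\varphi'(W_0)$. Given $u \in \Hom(T,A)$, let $\widetilde u$ be its component in $\Hom(T,E_j \cap V_I)$, extended by zero on $W_0 \oplus V_I$. Then $\widetilde u$ kills $E_j$ and has image in $E_j \cap V_I$, so $\widetilde u \in \mathfrak{n}_I$. Furthermore, $1+\widetilde u$ fixes $Y$ pointwise and maps $\bar V$ onto $W_0 \oplus (1+u)T$, and $\tr X\widetilde u = \tr \xi u$. Thus
\[
        \varphi\big(W_0 \oplus (1+u)T\big) = f\big((1+\widetilde u)\bar F\big) = \theta(\tr\xi u)h(\bar F).
\]
We conclude that $0 = \varphi'(W_0) = |\Hom(T,A)|\,h(\bar F)$, and $h(\bar F)=0$.
\end{proof}

\section{Polytabloids}\label{secpoly}

In this section we construct elements of $S^\lambda(V)$ with prescribed leading terms. They are built from one apartment cycle of a Steinberg module for each column of $\lambda$, and are close relatives of the generators used in \cite{James,Andrews2}.

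\bigbreak

A \emph{$\lambda$-frame} is a basis $v=(v_{ic})$ of $V$ indexed by the boxes of $\lambda$, where $i$ is the row and $c$ is the column. Let $C_c = C_c(v)$ be the span of the first $c$ columns, so that $C_0=0$ and $C_c=V$ for $c \geq \lambda_1$. A subspace $W \subseteq V$ induces subspaces
\[
        W^{(c)} = \big((W \cap C_c)+C_{c-1}\big)/C_{c-1} \subseteq C_c/C_{c-1}.
\]

\begin{definition}
The \emph{polytabloid} $\varepsilon_v \in M^\lambda(V)$ is defined as follows. Suppose that for each column $c$ there is a permutation $\sigma_c$ of its rows such that, for every $i$, the space $F_i^{(c)}$ is spanned by the images of the vectors $v_{\sigma_c(k)c}$ with $k>i$. Then $\varepsilon_v(F) = \prod_c \mathrm{sgn}(\sigma_c)$. For all other flags, $\varepsilon_v(F)=0$.
\end{definition}

Observe that $g\varepsilon_v=\varepsilon_{gv}$ for all $g \in GL(V)$, and that
\begin{equation}\label{eqpolysupport}
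        \varepsilon_v(F) \neq 0 \quad\text{implies}\quad \dim (C_c+F_1)/F_1 = c \quad\text{for } 0 \leq c \leq \lambda_1.
\end{equation}

\begin{lem}\label{lemharmonic}
For every $\lambda$-frame $v$, we have $\varepsilon_v \in S^\lambda(V)$.
\end{lem}

\begin{proof}
Consider one of the sums in (S$_i$). We may assume that it has a nonzero term, and that this term is $\varepsilon_v(F)$. As $G \subsetneq F_i$, there is a column $c$ with $G^{(c)} \subsetneq F_i^{(c)}$. This column has more than $i$ boxes, $G^{(c)}=F_{i+1}^{(c)}$, and $F_{i-1}^{(c)}/G^{(c)}$ is a plane with a basis given by two vectors $v'$ and $v''$ of the column.

\bigbreak

The subspaces $C_k$ induce a filtration of $Q=F_{i-1}/G$ with quotients $F_{i-1}^{(k)}/G^{(k)}$. By splitting the filtration, choose an involution $\tau$ of $Q$ that preserves it, exchanges $v'$ and $v''$ in the quotient $k=c$, and acts trivially on the other quotients. The flags $F'$ in the sum correspond to the subspaces $F_i'/G$ of $Q$ of a fixed dimension, so $\tau$ permutes them. If $\varepsilon_v(F') \neq 0$, then $(F'_i)^{(c)}/G^{(c)}$ is one of the lines $\langle v'\rangle$ and $\langle v''\rangle$. Applying $\tau$ replaces this line by the other one, which changes $\sigma_c$ by a transposition and leaves the other permutations alone. Hence the nonzero terms cancel in pairs.
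\end{proof}

\begin{lem}\label{lemlift}
Let $I=\{i_1<\cdots<i_{\lambda_1}\}$ and $X \in \mathfrak{x}_I$. Let $\bar v$ be a $\bar\lambda$-frame of $\bar V$ such that
\[
        Z_j \subseteq C_{a_j(I)}(\bar v) \quad\text{for all } j,
\]
and let $v$ be the $\lambda$-frame obtained by placing the row $e_{i_1},\hdots,e_{i_{\lambda_1}}$ above $\bar v$. Then
\begin{enumerate}
\item for $g \in N_I$ we have $E_j \subseteq C_{a_j(I)}(gv)$ for all $j$, and $\varepsilon_{gv} \in \bigoplus_{J \preceq I}M_J$; and
\item the component of $\sum_{g \in N_I}\psi_X(g)\varepsilon_{gv}$ in $M_I$ is $q^{\nu}\Phi_X(\varepsilon_{\bar v})$, where $\nu = \sum_{i \geq 2}\binom{\lambda_i}{2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\bar C_c = C_c(\bar v)$ and $D_c = \langle e_{i_1},\hdots,e_{i_c}\rangle$, so that $C_c(v) = D_c \oplus \bar C_c$. We have $E_j \cap V_I = D_{a_j(I)}$ and $E_j \cap \bar V \subseteq Z_j \subseteq \bar C_{a_j(I)}$. Hence $E_j \subseteq C_{a_j(I)}(v)$, and the same holds for $gv$ because $g$ preserves $E_j$. The rest of (1) follows from \eqref{eqtype} and \eqref{eqpolysupport}.

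\bigbreak

For (2), let
\[
        \mathfrak{m} = \{u \in \Hom(\bar V,V_I) \mid u\bar C_c \subseteq D_{c-1} \text{ for } 1 \leq c \leq \lambda_1\},
\]
a space of dimension $\nu$. If $b \notin I$, then $e_b \in \bar C_{a_b(I)}$, so $ue_b \in E_b$ for all $u \in \mathfrak{m}$. Thus $\mathfrak{m} \subseteq \mathfrak{n}_I$. Furthermore, $Xe_{i_c} \in Z_{i_c} \subseteq \bar C_c$, so $uXe_{i_c} \in D_{c-1}$. Hence $\tr Xu=0$, and $\psi_X$ is trivial on $1+\mathfrak{m}$.

\bigbreak

We claim that, for $u \in \mathfrak{n}_I$,
\begin{equation}\label{eqtop}
        \varepsilon_v\big((1+u)\bar F\big) = \begin{cases} \varepsilon_{\bar v}(\bar F) & \text{if } u \in \mathfrak{m},\\ 0 & \text{otherwise.}\end{cases}
\end{equation}
If $u \in \mathfrak{m}$, then $1+u$ preserves each $C_c(v)$ and acts trivially on the successive quotients, so the left side equals $\varepsilon_v(\bar F)=\varepsilon_{\bar v}(\bar F)$. Conversely, suppose that the left side is nonzero, and let $F_1=(1+u)\bar V$. Then
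\[
        F_1 \cap C_c(v) = (1+u)\{x \in \bar C_c \mid ux \in D_c\}.
\]
By \eqref{eqpolysupport} this space has the same dimension as $\bar C_c$, hence $u\bar C_c \subseteq D_c$ for all $c$. It follows that $F_1^{(c)}$ is the graph of the map $\bar C_c/\bar C_{c-1} \to D_c/D_{c-1}$ induced by $u$. As $F_1^{(c)}$ is spanned by vectors of the frame, this map is zero. Thus $u \in \mathfrak{m}$, which proves \eqref{eqtop}. For $g' \in N_I$ we now have
\[
        \sum_{g \in N_I}\psi_X(g)\varepsilon_v(g^{-1}g'\bar F) = \sum_{u \in \mathfrak{m}}\psi_X\big(g'(1-u)\big)\varepsilon_{\bar v}(\bar F) = q^\nu\psi_X(g')\varepsilon_{\bar v}(\bar F). \qedhere
\]
\end{proof}

\section{The standard basis}\label{secbasis}

We now iterate the constructions of the last two sections.

\subsection{Construction of the basis}

By a \emph{tableau} we mean a filling of $\lambda$ with $1,\hdots,n$ that increases along the rows. It is \emph{standard} if it also increases down the columns. For a tableau $t$, let $I(t)$ be its first row, and write $a_j(t)=a_j(I(t))$. Let $\bar t$ be the tableau of shape $\bar\lambda$ obtained by deleting the first row and renumbering the other entries in order. Put $t^1=t$ and $t^{i+1}=\overline{t^i}$. We order the tableaux of shape $\lambda$ by declaring that $s<t$ if $I(s)<I(t)$, or if $I(s)=I(t)$ and $\bar s<\bar t$.

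\bigbreak

A \emph{label} of $t$ is a sequence of matrices $\mathbf{X}=(X_1,\hdots,X_d)$ with $X_i \in \mathfrak{x}_{I(t^i)}$. We write $\bar{\mathbf{X}}=(X_2,\hdots,X_d)$, which is a label of $\bar t$. Starting from the constant function $1$ when $n=0$, define
\[
        m_e(t,\mathbf{X}) = \Phi_{X_1}\big(m_{e^{X_1}}(\bar t,\bar{\mathbf{X}})\big).
\]
By \eqref{eqfourier} and induction, these functions form a basis of $M^\lambda(V)$. The \emph{batch} $M_t$ is the span of the $m_e(t,\mathbf{X})$ for fixed $t$. Observe that
\begin{enumerate}
\item $M_I$ is the direct sum of the batches $M_t$ with $I(t)=I$;
\item the rank of $M_t$ is the number of flags in the Schubert cell indexed by $t$; and
\item if $d \leq 2$, then $M_t$ is the module of functions on that cell.
\end{enumerate}

\begin{definition}
A matrix $X \in \mathfrak{x}_{I(t)}$ is \emph{$t$-admissible} if
\[
        a_{z_j(X)}(\bar t) \leq a_j(t) \quad\text{for all } j,
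\]
that is, if $I(\bar t) \in \mathcal{J}(X)$. A label $\mathbf{X}$ of $t$ is \emph{admissible} if $X_i$ is $t^i$-admissible for all $i$.
\end{definition}

Given $t$ and $\mathbf{X}$, let $e^1=e$, and let $e^{i+1}=(e^i)^{X_i}$ be the ordered basis constructed from $e^i$, $I(t^i)$, and $X_i$ as in Section~\ref{seccell}. Let $v$ be the $\lambda$-frame whose $i$th row lists, in order, the vectors of $e^i$ indexed by $I(t^i)$. Let $N_i$ be the group $N_{I(t^i)}$ formed with respect to $e^i$. It acts on the span of $e^i$, and we extend this action to $V$ by fixing the first $i-1$ rows of $v$. Define
\begin{equation}\label{eqbasis}
        \beta_e(t,\mathbf{X}) = q^{-\gamma(\lambda)}\sum_{g_1 \in N_1}\cdots\sum_{g_d \in N_d}\psi_{X_1}(g_1)\cdots\psi_{X_d}(g_d)\,\varepsilon_{g_1\cdots g_dv},
\end{equation}
where $\gamma(\lambda)=\sum_i (i-1)\binom{\lambda_i}{2}$. This formula is the same for all $R$, and $\beta_e(t,\mathbf{X}) \in S^\lambda(V)$ by Lemma~\ref{lemharmonic}.

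\begin{thm}\label{thmbasis}
Let $\lambda$ be any partition.
\begin{enumerate}
\item If $\mathbf{X}$ is an admissible label of $t$, then
\[
        \beta_e(t,\mathbf{X}) \in m_e(t,\mathbf{X})+\sum_{s<t}M_s.
\]
\item If $\mathcal{I}$ is closed, then the vectors $\beta_e(t,\mathbf{X})$ with $I(t) \in \mathcal{I}$ and $\mathbf{X}$ admissible form an $R$-basis of $S^\lambda(V) \cap M_\mathcal{I}$.
\end{enumerate}
In particular, the vectors $\beta_e(t,\mathbf{X})$ with $\mathbf{X}$ admissible form an $R$-basis of $S^\lambda(V)$.
\end{thm}

\begin{proof}
We use induction on $d$, for all spaces $V$ and all ordered bases $e$ at once. Along with (1) and (2) we prove the following statement.
\begin{enumerate}
\item[(3)] If $\mathbf{X}$ is admissible, then every frame $w=g_1\cdots g_dv$ in \eqref{eqbasis} has $E_j \subseteq C_{a_j(t)}(w)$ for all $j$.
\end{enumerate}
The case $d=0$ is trivial, so assume that $d \geq 1$.

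\bigbreak

Let $\mathbf{X}$ be an admissible label of $t$, and write $I=I(t)$ and $X=X_1$. The frames in the formula for $\beta_{e^X}(\bar t,\bar{\mathbf{X}})$ are the frames $\bar w=g_2\cdots g_d\bar v$, where $\bar v$ is $v$ without its first row. As $Z_j$ is spanned by the first $z_j(X)$ vectors of $e^X$, statement (3) for $\bar t$ and the admissibility of $X$ give
\[
        Z_j \subseteq C_{a_{z_j(X)}(\bar t)}(\bar w) \subseteq C_{a_j(t)}(\bar w).
\]
Thus Lemma~\ref{lemlift} applies to every $\bar w$, and the $\lambda$-frame that it attaches to $\bar w$ is $g_2\cdots g_dv$. Its first part proves (3) for $t$. Since $\gamma(\lambda)=\gamma(\bar\lambda)+\nu$, the two parts together give
\begin{equation}\label{eqrecursion}
        \beta_e(t,\mathbf{X}) \in \Phi_X\big(\beta_{e^X}(\bar t,\bar{\mathbf{X}})\big)+\bigoplus_{J \prec I}M_J.
\end{equation}
The map $\Phi_X$ sends the batch of $\bar s$, formed with respect to $e^X$, into the batch of the tableau $s$ with first row $I$ and remainder $\bar s$. Hence (1) follows from \eqref{eqrecursion} and (1) for $\bar t$.

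\bigbreak

The vectors listed in (2) lie in $M_\mathcal{I}$ by \eqref{eqrecursion}, and they are linearly independent by (1). Let $f$ be a nonzero element of $S^\lambda(V) \cap M_\mathcal{I}$, and let $I \in \mathcal{I}$ be largest in the order $<$ such that $f_I \neq 0$. By Proposition~\ref{propleading},
\[
        f_I = \sum_{X \in \mathfrak{x}_I}\Phi_X(h_X) \quad\text{with}\quad h_X \in S_X.
\]
Apply (2) to $\bar V$, the basis $e^X$, and the closed collection $\mathcal{J}(X)$. It shows that $h_X$ is a linear combination of vectors $\beta_{e^X}(\bar t,\bar{\mathbf{X}})$ with $\bar{\mathbf{X}}$ admissible and $I(\bar t) \in \mathcal{J}(X)$. For each of these, $(X,\bar{\mathbf{X}})$ is an admissible label of the tableau $t$ with first row $I$ and remainder $\bar t$. By \eqref{eqrecursion}, subtracting the corresponding combination of the $\beta_e(t,\mathbf{X})$ from $f$ leaves an element of $S^\lambda(V) \cap M_\mathcal{I}$ whose nonzero components all have index less than $I$. Repeating this step proves (2).
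\end{proof}

The last paragraph of the proof is a straightening algorithm. Unitriangularity also has the following consequence.

\begin{cor}
An element of $S^\lambda(V)$ is determined by its coefficients on the vectors $m_e(t,\mathbf{X})$ with $\mathbf{X}$ admissible, and these coefficients can be chosen arbitrarily.
\end{cor}

\subsection{Relationship to the method of little groups}

Let $R=\mathbb{C}$. The subspaces $S^\lambda(V) \cap \bigoplus_{J \leq I}M_J$ form a filtration of $S^\lambda(V)$ by $UT_n(\F)$-submodules. Let $S_I \subseteq M_I$ be the quotient indexed by $I$. The group
\[
        H_I = \{g \in UT_n(\F) \mid gV_I=V_I \text{ and } g\bar V=\bar V\} \cong UT_{\lambda_1}(\F) \times UT_{n-\lambda_1}(\F)
\]
normalizes $N_I$. When $I=[\lambda_1]$, the pattern group $N_I \rtimes H_I$ is $UT_n(\F)$, decomposed as in \cite[Section 5]{Andrews1}. Following \cite{Andrews1}, if $\psi$ is a character of $N_I$ and $\chi$ is a character of its stabilizer $K$ in $H_I$, we write $\psi \rtimes \chi$ for the character of $N_I \rtimes H_I$ induced from the character $gk \mapsto \psi(g)\chi(k)$ of $N_IK$.

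\begin{cor}
We have $S_I = \bigoplus_X \Phi_X(S_X)$. The character of $N_I \rtimes H_I$ on $S_I$ is
\[
        \sum_X \psi_X^{-1} \rtimes \chi_X,
\]
where $\psi_X$ runs over representatives of the $H_I$-orbits, and $\chi_X$ is the character of the stabilizer of $\psi_X$ on $S_X$.
\end{cor}

\begin{proof}
One containment is Proposition~\ref{propleading}. The other follows from \eqref{eqrecursion} and Theorem~\ref{thmbasis} for $\bar\lambda$. The group $N_I$ acts on $\Phi_X(S_X)$ by $\psi_X^{-1}$, so $H_I$ permutes these summands as it permutes the characters. If $k \in H_I$ fixes $\psi_X$, then $k\Phi_X(h)=\Phi_X(kh)$. Hence the sum over each orbit is the stated induced module.
\end{proof}

\section{Rank polynomials}\label{secrank}

It remains to count the admissible labels. For a tableau $t$, let
\[
        \delta_j(t) = \max\{z \mid 0 \leq z \leq n-\lambda_1 \text{ and } a_z(\bar t) \leq a_j(t)\}-\big(j-a_j(t)\big).
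\]
By \eqref{eqz}, a matrix $X \in \mathfrak{x}_{I(t)}$ is $t$-admissible exactly when
\begin{equation}\label{eqrank}
        \rank X[j] \leq \delta_j(t) \quad\text{for all } j.
\end{equation}
Note that $\delta_j(t) \geq 0$ if and only if the second row of $t$ has at most $a_j(t)$ entries that are at most $j$. In that case $\delta_j(t)$ counts the entries below the first row that are greater than $j$ and less than the entry in position $(2,a_j(t)+1)$. If $\lambda$ has no such position, the second restriction is omitted.

\bigbreak

A \emph{placement} on $I$ is a set $\rho \subseteq B_I$ of arcs, no two of which share an endpoint. In other words, $\rho$ is a set partition of $[n]$ whose arcs all run from $I$ to its complement. With arcs labeled by $\F^\times$, such set partitions index supercharacters of $UT_n(\F)$. Define
\begin{align*}
        \rho[j] &= |\{(a,b) \in \rho \mid a \leq j<b\}| \quad\text{and}\\
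        \mathrm{h}(\rho) &= |\{(a,b) \in B_I \mid (a',b) \in \rho \text{ for some } a'<a, \text{ or } (a,b') \in \rho \text{ for some } b'>b\}|.
\end{align*}
The next lemma is the usual elimination argument on a Ferrers board (see Haglund \cite{Haglund}).

\begin{lem}\label{lemrook}
The space $\mathfrak{x}_I$ is a disjoint union of sets $O_\rho$, indexed by the placements on $I$, such that $|O_\rho| = (q-1)^{|\rho|}q^{\mathrm{h}(\rho)}$ and $\rank X[j]=\rho[j]$ for all $X \in O_\rho$ and all $j$.
\end{lem}

\begin{proof}
Call the index of the last nonzero coordinate of a vector its \emph{pivot}. We read the columns $a \in I$ of $X$ in increasing order. The arcs will be chosen so that, for $j \geq a$, the span of the columns up to $a$, with its first $j$ coordinates set to zero, has as its pivots the right endpoints greater than $j$ of the arcs chosen up to $a$. This gives $\rank X[j]=\rho[j]$.

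\bigbreak

Let $L$ be the span of the columns before $a$, with its first $a$ coordinates set to zero. Column $a$ is uniquely the sum of an element of $L$ and a vector $y$ that vanishes at the pivots of $L$. If $y \neq 0$ has pivot $b$, we add the arc $(a,b)$, and if $y=0$ we add no arc. This preserves the stated property. Given $\rho$, the element of $L$ contributes a factor of $q$ for each $b''>a$ that ends an earlier arc. If $(a,b) \in \rho$, then $y$ contributes a factor of $q-1$, and a factor of $q$ for each other $b'' \notin I$ with $a<b''<b$. The product over all $a$ is $(q-1)^{|\rho|}q^{\mathrm{h}(\rho)}$.
\end{proof}

Define
\[
        \kappa_t(x) = \sum_\rho (x-1)^{|\rho|}x^{\mathrm{h}(\rho)} \quad\text{and}\quad r_t(x) = \prod_{i=1}^d \kappa_{t^i}(x),
\]
where the sum is over the placements $\rho$ on $I(t)$ with $\rho[j] \leq \delta_j(t)$ for all $j$. Let $\mathcal{B}_t$ be the set of vectors $\beta_e(t,\mathbf{X})$ with $\mathbf{X}$ admissible.

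\begin{thm}\label{thmrank}
For every tableau $t$ we have $|\mathcal{B}_t|=r_t(q)$, and $r_t$ is a polynomial in $x-1$ with nonnegative integer coefficients that do not depend on $q$ or $R$. If $t$ is standard then $r_t(1)=1$, and otherwise $r_t=0$. In particular, the conjecture of Dipper--James holds for all partitions.
\end{thm}

\begin{proof}
The admissibility conditions on $X_1,\hdots,X_d$ are independent of one another, so the first claims follow from \eqref{eqrank} and Lemma~\ref{lemrook}. If all $\delta_j(t^i)$ are nonnegative, then the empty placement contributes $1$ to each $\kappa_{t^i}(1)$ and the other placements contribute $0$. If some $\delta_j(t^i)$ is negative, then $\kappa_{t^i}=0$. The numbers $\delta_j(t^i)$ are nonnegative for all $j$ exactly when each entry of row $i+1$ of $t$ exceeds the entry above it. The last claim now follows from Theorems~\ref{thmjames} and \ref{thmbasis}.
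\end{proof}

\begin{remark}
If $d=2$, then \eqref{eqrank} is equivalent to $\rank X[j] \leq 2a_j(t)-j$ for all $j$. Up to conventions, these are the conditions that define the rank polynomials of \cite{BDJL}. For example, the tableau with rows $124$ and $356$ has $r_t(x)=x^4(x^3+x^2-x)$.
\end{remark}

Comparing dimensions gives an expansion of the $q$-hook formula.

\begin{cor}
For every partition $\lambda$ of $n$,
\[
        x^{\sum_i(i-1)\lambda_i}\,\frac{\prod_{k=1}^n(x^k-1)}{\prod_h(x^h-1)} = \sum_{t \text{ standard}}\ \prod_{i=1}^d \kappa_{t^i}(x).
\]
\end{cor}

\begin{example}
Let $\lambda=(2,2,2)$. The five standard tableaux, listed by rows, give the following polynomials.
\[
\begin{array}{c|ccccc}
        t & 12/34/56 & 12/35/46 & 13/24/56 & 13/25/46 & 14/25/36 \\ \hline
        \kappa_t & x^8 & x^8 & x^4 & x^7 & x^4 \\
        \kappa_{\bar t} & x^4 & x^2 & x^4 & x^2 & x^2 \\
        r_t & x^{12} & x^{10} & x^8 & x^9 & x^6
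\end{array}
\]
The third and fourth tableaux have the same first row $\{1,3\}$. The third has $\delta_2=0$, which forces three of the seven entries of $X_1$ to vanish, while the fourth has $\delta_2=1$ and imposes no condition. The sum $q^6(1+q^2+q^3+q^4+q^6)$ agrees with Theorem~\ref{thmjames}.
\end{example}

\section{Further directions}\label{secfurther}

Our batches measure $F_1$ against the fixed flag $E_1 \subseteq E_2 \subseteq \cdots$, but they measure $F_2$ against a flag that depends on $X_1$, and so on. One could instead filter $S^\lambda(V)$ by the ordinary Schubert cells of the variety of $\lambda$-flags. We do not know whether the quotients of that filtration have polynomial dimensions independent of the field when $d \geq 3$. For three rows and the order used above, the description of $S_I$ reduces this question to one about the two-row module $S^{\bar\lambda}(\bar V)$, namely to describe its vectors that satisfy Schubert conditions for two different flags.

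\bigbreak

The even-dimensional unipotent orthogonal, symplectic, and unitary groups have semidirect product decompositions with abelian normal subgroups, which are used in \cite[Section 6]{Andrews1} to obtain their supercharacters from those in type $A$. It is natural to ask whether these decompositions lead in the same way to bases of unipotent modules of the other classical groups.

\end{document}
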